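\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand\N{\mathbb{N}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\KK{\mathbb{K}}
\newcommand\TT{\mathbb{T}}
\newcommand\D{\mathcal{D}}
\renewcommand\S{\mathcal{S}}
\newcommand\OO{\mathcal{O}}
\newcommand\W{\mathcal{W}}
\newcommand\mm{\mathfrak{m}}
\DeclareMathOperator\val{val}
\DeclareMathOperator\dist{dist}
\DeclareMathOperator\supp{supp}

\begin{document}

\title[Division by multipliers and convolutors]{Weighted function spaces: division by multipliers and convolutors}
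\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the division problem for smooth multipliers in any number of variables. A function $F\in\OO_M(\R^d)$ satisfies $F\cdot\S'=\S'$ if and only if a {\L}ojasiewicz inequality holds uniformly for all factors of $F$ on small balls. This is equivalent to a semialgebraic condition on the Taylor polynomials of $F$ of one fixed order, and also to the divisibility of all finite measures. We thereby characterize the surjective convolution operators on $\S'(\R^d)$, which had been done for $d=1$. The same criterion governs weighted spaces of Gelfand--Shilov type and closed principal ideals of smooth functions. As applications, we show that the classical {\L}ojasiewicz inequality suffices when the formal hypersurfaces of $F$ are normal, and that every distribution can be divided by a nonzero real solution of a second order elliptic equation with smooth coefficients.
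\end{abstract}

\maketitle

\section{Introduction}

Once the multipliers and convolutors of a space of generalized functions have been identified, one wants to solve the equations they define. Let $\S=\S(\R^d)$ be the Schwartz space, with multiplier space $\OO_M$ and convolutor space $\OO_C'$. For $F\in\OO_M$ and $S\in\OO_C'$, these equations are
\[
F\cdot T=U\qquad\text{and}\qquad S*T=U,
\]
and the Fourier transform turns one into the other. For which $F$ is there a solution $T\in\S'$ for every $U\in\S'$? This is the division problem, which goes back to Schwartz \cite{Schwartz}. Its local version concerns $F\in C^\infty(\Omega)$ and $T,U\in\D'(\Omega)$, and amounts to asking when $F$ generates a closed ideal of $C^\infty(\Omega)$.

H\"ormander \cite{Hormander} showed that one can divide by nonzero polynomials, and {\L}ojasiewicz \cite{Lojasiewicz} settled the local problem for real analytic functions. See \cite{BM} for quasianalytic functions and \cite{Malgrange,Tougeron} for the theory of closed ideals. For a general smooth $F$, two conditions are classical. It is necessary that $|F|$ be locally bounded below by a power of the distance to the zero set of $F$ (the {\L}ojasiewicz inequality). By H\"ormander's argument, it is sufficient that $F$ be nowhere flat and that its jet of each order satisfy such an inequality. Neither condition is a characterization, as is shown by
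\[
x_1\bigl(x_1^2+e^{-1/x_2^2}\bigr)\qquad\text{and}\qquad x_1^2-e^{-1/x_2^2};
\]
cf.\ \cite[Chapter V]{Tougeron}. The first function satisfies the necessary condition, but division fails because its second factor does not. The second function violates the sufficient condition, but allows division because it is a product of two real functions without critical points.

On the convolution side, Ehrenpreis \cite{Ehrenpreis} characterized the surjective convolution operators on $\D'(\R^d)$. For $\S'$, necessary conditions were found by Sznajder and Ziele\'zny \cite{SZ} and by Abdullah \cite{Abdullah}. The result closest to ours is due to Bonet, Frerick, and Jord\'a \cite{BFJ}, who solved the problem in $\S'(\R)$. There the zeros of $F$ must be isolated, and the criterion is expressed through their number and position. To our knowledge, no characterization was available for $d\ge2$, even locally. We give one in every dimension. It says that the mechanism in the first example, a factor that is very small far from its zeros, is the only obstruction, provided that one admits factors defined on small balls only.

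Our global setting is that of Neyt and Sawano \cite{NS}. To a solid translation-invariant Banach function space $E$ and a weight function system $\W=(w_n)_{n\in\N}$ they attach the space
\[
E^\infty_\W=\{f\in C^\infty(\R^d)\mid f^{(\alpha)}w_n\in E\text{ for all }n\in\N,\ \alpha\in\N^d\},
\]
and they describe its multipliers and convolutors. Examples are $\S$, the spaces $\D_{L^p}$, and the Hasumi--Silva space. We determine by which multipliers one can divide in the dual of $E^\infty_\W$.

The obstructions to division, which we call \emph{defects}, are introduced in Section~\ref{s2}. Section~\ref{s3} contains the main new step: in the absence of defects, any polynomial bounds for the derivatives of a quotient improve to universal ones. To prove this, we regard a sequence of smooth functions on shrinking balls as a single convergent power series over Robinson's field of asymptotic numbers \cite{LR}. These series have unique factorization, so a quotient can be reduced to lowest terms, and a small denominator produces a defect. In Section~\ref{s4} we combine this with an induction on the order of vanishing, modeled on \cite{Hormander}, and obtain a uniform local division estimate.

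The local problem is solved in Section~\ref{s5}; see Theorem~\ref{t:local}. There we also apply the criterion to functions with normal formal hypersurfaces (Theorem~\ref{t:normal}) and to solutions of elliptic equations (Theorem~\ref{t:elliptic}). Section~\ref{s6} treats the spaces $E^\infty_\W$; see Theorem~\ref{t:weighted}.

We end the introduction with the statement for tempered distributions. Here $B(x,r)$ is a closed ball in $\R^d$, $\|u\|_{N,B}$ is the $C^N$-norm of $u$ on $B$, and $\|p\|$ is the sum of the moduli of the coefficients of a complex polynomial $p$.

\begin{theorem}\label{t:intro}
Let $S\in\OO_C'$ and $F=\widehat S\in\OO_M$. The following statements are equivalent.
\begin{itemize}
\item[$(i)$] $F\cdot\S'=\S'$, that is, $S*\S'=\S'$.
\item[$(ii)$] $F\cdot\S'$ contains every finite complex measure.
\item[$(iii)$] There are integers $N,n\ge1$ with the following property. If $x\in\R^d$, $0<r\le(2+|x|)^{-n}$, and $F=uv$ on $B=B(x,r)$ with smooth $u,v$ such that
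\[
\|u\|_{N,B}\le1/r,\qquad\|v\|_{N,B}\le1/r,\qquad|u(x)|\le r^N,
\]
then $u$ has a zero in $B$.
\item[$(iv)$] There are integers $N,n\ge1$ with the following property. If $x\in\R^d$, $0<r\le(2+|x|)^{-n}$, and $F(x+y)=p(y)q(y)+O(|y|^{N^2+1})$ as $y\to0$ with polynomials $p,q$ of degree at most $N^2$ such that
\[
\|p\|\le1/r,\qquad\|q\|\le1/r,\qquad|p(0)|\le2r^N,
\]
then $|p(y)|<r^N$ for some $y\in B(0,r)$.
\end{itemize}
\end{theorem}

Condition $(iv)$ does not refer to the zero set of $F$. It tests one Taylor polynomial at a time, and by the Tarski--Seidenberg theorem the test consists of finitely many polynomial inequalities in $r$ and the Taylor coefficients. We deduce Theorem~\ref{t:intro} from the general theory at the end of Section~\ref{s6}.

\section{Jets and defects}\label{s2}

In this section we define the two kinds of defects and record their elementary properties. Functions are complex-valued unless stated otherwise, and $\N=\{0,1,2,\dots\}$. For a closed ball $B$, the space $C^\infty(B)$ consists of the functions that are smooth near $B$. We write $Z(f)$ for the set of real zeros of $f$.

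The Taylor series of $f$ at $x$ is $J_xf=\sum_\alpha f^{(\alpha)}(x)X^\alpha/\alpha!$, and $J^k_xf$ is its part of degree at most $k$. The function $f$ is \emph{flat} at $x$ if $J_xf=0$. We put
\[
|f|_{k,x}=\|J_x^kf\|,\qquad|f|_{-1,x}=0,\qquad\|f\|_{k,K}=\sup_{x\in K}|f|_{k,x}.
\]
These seminorms are submultiplicative. If $J^{m-1}_xf=0$ and $r\le1$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\|f\|_{j,B(x,r)}\le C_m\,r^{m-j}\max_{|\alpha|=m}\sup_{B(x,r)}|f^{(\alpha)}|,\qquad j\le m.
\end{equation}
All constants may depend on $d$.

\begin{definition}\label{d:defect}
Let $N\ge1$ be an integer and $0<r\le1$.
\begin{itemize}
\item[$(i)$] $F$ has a \emph{smooth $N$-defect of size $r$ at $x$} if $F=uv$ on $B=B(x,r)$, where $u,v\in C^\infty(B)$ and
\[
\|u\|_{N,B},\ \|v\|_{N,B}\le1/r,\qquad|u(x)|\le r^N,\qquad u\text{ has no zero in }B.
\]
\item[$(ii)$] $F$ has an \emph{algebraic $N$-defect of size $r$ at $x$} if $J_x^{N^2}F=J_0^{N^2}(pq)$, where $p,q$ are polynomials of degree at most $N^2$ and
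\[
\|p\|,\ \|q\|\le1/r,\qquad|p(0)|\le2r^N,\qquad|p|\ge r^N\text{ on }B(0,r).
\]
\end{itemize}
\end{definition}

Constant factors already control the order of vanishing.

\begin{lemma}\label{l:order}
If $F$ has no algebraic $N$-defect of size $r$ at $x$, then $|F|_{N^2,x}>r^N$.
\end{lemma}

\begin{proof}
Otherwise $p=r^N$ and $q=r^{-N}J^{N^2}_xF$ form such a defect.
\end{proof}

\begin{lemma}\label{l:algsmooth}
Let $N\ge1$ and $N'=2N+1$. There is $r_0=r_0(N)>0$ with the following property. If $F$ has an algebraic $N'$-defect of size $r\le r_0$ at $x$, and $\|F\|_{N'^2+1,B(x,r)}\le1/r$, then $F$ has a smooth $N$-defect of size $r^2$ at $x$.
\end{lemma}

\begin{proof}
We may take $x=0$. Let $p,q$ form the defect, and put $B=B(0,r^2)$, $u=p$, and $v=F/p=q+(F-pq)/p$. The derivatives of $F-pq$ of order $N'^2+1$ are bounded by $Cr^{-2}$ on $B$. By \eqref{eq:taylor} and the quotient rule,
\[
\|F-pq\|_{N,B}\le Cr^{2N'^2-2N},\qquad\|1/p\|_{N,B}\le Cr^{-N-N'(N+1)}.
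\]
The sum of the two exponents is $N'(3N+1)-3N>0$. Hence $\|u\|_{N,B}$ and $\|v\|_{N,B}$ are at most $C/r$, with $C=C(N)$. For small $r$ we have $C/r\le r^{-2}$ and $|u(0)|\le2r^{2N+1}\le r^{2N}$.
\end{proof}

The next lemma explains why defects prevent division.

\begin{lemma}\label{l:test}
For each $j\in\N$ there is $C_j>0$ with the following property. If $F$ has a smooth $(j+2)$-defect of size $r$ at $x$, then some $h\in\D(\R^d)$ supported in $B(x,r)$ satisfies $|h(x)|\ge1/r$ and $\|Fh\|_{j,B(x,r)}\le C_j$.
\end{lemma}

\begin{proof}
Fix $\chi\in\D(\R^d)$ supported in the open unit ball, with $\chi(0)=1$. Take $h=r^{j+1}\chi((\cdot-x)/r)/u$, so that $Fh=r^{j+1}\chi((\cdot-x)/r)\,v$.
\end{proof}

We will twice use the following form of Ekeland's variational principle \cite{Ekeland}. Balls of radius zero are allowed in it.

\begin{lemma}\label{l:descent}
Let $0<\theta<1$, and let $\phi\ge0$ be continuous on $D=B(x,\phi(x)/(1-\theta))$. Then there is a point $y$ such that $\phi(y)\le\phi(x)$, $B(y,\phi(y))\subseteq D$, and $\phi\ge\theta\phi(y)$ on $B(y,\phi(y))$.
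\end{lemma}

\begin{proof}
Let $y$ minimize $\phi$ on the compact set $\Sigma=\{z\in D\mid(1-\theta)|z-x|+\phi(z)\le\phi(x)\}$, which contains $x$. The first two assertions follow from $y\in\Sigma$. A point $z\in B(y,\phi(y))$ with $\phi(z)<\theta\phi(y)$ would belong to $\Sigma$, contrary to minimality.
\end{proof}

\section{A self-improving estimate}\label{s3}

Throughout this section and the next, the integer $N\ge1$ is fixed and $b=7N^3$.

\begin{definition}
Let $M\ge2$ be an integer. A ball $B=B(x,\delta)$ is \emph{$M$-admissible for} $F\in C^\infty(B)$ if $0<\delta\le1/M$, $\|F\|_{M,B}\le1/\delta$, and $F$ has no algebraic $N$-defect of size at most $\delta$ at any point of $B$.
\end{definition}

Every ball of positive radius inside an $M$-admissible ball is $M'$-admissible for $2\le M'\le M$. The goal of this section is the following result. The point is that the exponent in its conclusion does not depend on those in its hypothesis.

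\begin{proposition}\label{p:improve}
For every sequence $(\gamma_j)_{j\in\N}$ of positive numbers and every $k\in\N$ there is $M$ with the following property. If $B=B(y,\rho)$ is $M$-admissible for a function $F$, and $h\in C^\infty(B)$ satisfies
\begin{equation}\label{eq:moderate}
\|Fh\|_{M,B}\le1,\qquad\|h\|_{j,B}\le\rho^{-\gamma_j}\quad(j\le M),
\end{equation}
then $|h|_{k,y}\le\rho^{-b(k+1)}$.
\end{proposition}

\subsection{Power series over asymptotic numbers}

Fix a sequence $(\rho_n)$ in $(0,1)$ tending to zero and a free ultrafilter $\mathcal U$ on $\N$. ``Almost all $n$'' means all $n$ in some member of $\mathcal U$, and sequences need only be defined for almost all $n$. For a complex sequence $(z_n)$ put
\[
\val(z_n)=\lim_{\mathcal U}\frac{\log|z_n|}{\log\rho_n}\in[-\infty,\infty],
\]
the quotient being $\infty$ when $z_n=0$. Thus $\val(z_n)>t$ implies $|z_n|\le\rho_n^t$ for almost all $n$, which in turn implies $\val(z_n)\ge t$. A sequence is \emph{moderate} if $\val(z_n)>-\infty$. The moderate sequences modulo those with $\val(z_n)=\infty$ form a field $\KK$, on which $\val$ is a real valuation. This is the complex form of Robinson's field \cite{LR}.

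The field $\KK$ is complete. Indeed, let $c_j\in\KK$ with $\val c_j\to\infty$, and choose real numbers $t_j<\val c_j$ tending to $\infty$. Replacing exceptional terms by zero, we find representatives with $|c_{j,n}|\le2^{-j}\rho_n^{t_j}$ for all $n$. Then $\sum_jc_j$ converges to the class of $(\sum_jc_{j,n})_n$.

The \emph{Tate algebra} over $\KK$ is
\[
\TT=\Bigl\{P=\sum_{\alpha\in\N^d}c_\alpha X^\alpha\in\KK[[X]]\Bigm|\val c_\alpha\to\infty\Bigr\},\qquad\val P=\min_\alpha\val c_\alpha.
\]
We use two standard facts \cite[Sections 5.1.2 and 5.2.6]{BGR}: $\val(PQ)=\val P+\val Q$, and $\TT$ is a Noetherian unique factorization domain.

A \emph{real point} is the class $a\in\KK^d$ of a sequence $(a_n)$ in $B(0,1)\subset\R^d$. Its coordinates have nonnegative valuation, so $\tau_aP=P(a+X)$ defines an automorphism of $\TT$ preserving $\val$. We say that a sequence $(f_n)$ in $C^\infty(B(0,1))$ \emph{represents} $P\in\TT$ if, for every such $(a_n)$, the coefficients of $J_{a_n}f_n$ are moderate and their classes are the coefficients of $\tau_aP$. In that case, letting $a_n$ maximize $|f_n|_{j,\cdot}$, we see that
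\begin{equation}\label{eq:repbound}
\val\bigl(\|f_n\|_{j,B(0,1)}\bigr)\ge\val P,\qquad j\in\N.
\end{equation}

\begin{lemma}\label{l:represent}
The following statements hold.
\begin{itemize}
\item[$(i)$] Every $P\in\TT$ is represented by some sequence.
\item[$(ii)$] If $g_n\in C^\infty(B(0,\rho_n))$ and $\|g_n\|_{n,B(0,\rho_n)}\le1/\rho_n$, then the functions $f_n=g_n(\rho_n\,\cdot)$ represent some $P\in\TT$ with $\val P\ge-1$.
\end{itemize}
\end{lemma}

\begin{proof}
A sequence of polynomials of fixed degree with moderate coefficients represents its class. Let $P=\sum c_\alpha X^\alpha\in\TT$, with representatives $(c_{\alpha,n})_n$ of the $c_\alpha$. Since $\tau_a$ preserves $\val$, it follows that $(f_n)$ represents $P$ as soon as
\begin{equation}\label{eq:tail}
\lim_{m\to\infty}\val\Bigl(\Bigl\|f_n-\sum_{|\alpha|<m}c_{\alpha,n}X^\alpha\Bigr\|_{j,B(0,1)}\Bigr)=\infty,\qquad j\in\N.
\end{equation}

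$(i)$ As above, choose the representatives so that $|c_{\alpha,n}|\le2^{-|\alpha|}\rho_n^{t_\alpha}$ for all $n$, where $t_\alpha\to\infty$. The series $f_n=\sum c_{\alpha,n}X^\alpha$ converge in the open polydisc of radius $2$. The valuation in \eqref{eq:tail} is at least $\min_{|\alpha|\ge m}t_\alpha$.

$(ii)$ Put $c_{\alpha,n}=\rho_n^{|\alpha|}g_n^{(\alpha)}(0)/\alpha!$. Then $\val(c_{\alpha,n})\ge|\alpha|-1$, which defines $P\in\TT$ with $\val P\ge-1$. By \eqref{eq:taylor}, the valuation in \eqref{eq:tail} is at least $m-1$ when $m\ge j$.
\end{proof}

\begin{lemma}\label{l:coprime}
Let $P,R\in\TT$ be coprime and let $a$ be a real point. If $\tau_aR\in\tau_aP\cdot\KK[[X]]$, then $P(a)\ne0$.
\end{lemma}

\begin{proof}
After applying $\tau_a$ we may assume $a=0$. Write $R=HP$ with $H\in\KK[[X]]$, and let $\mm=(X_1,\dots,X_d)\subset\TT$. If $H_j$ is the part of $H$ of degree less than $j$, then $R-H_jP\in\TT$ has no terms of degree less than $j$, and so lies in $\mm^j$. Thus $R\in P\TT+\mm^j$ for all $j$. Krull's intersection theorem for the module $\TT/P\TT$ gives $W\in1+\mm$ with $WR\in P\TT$. By coprimality $P$ divides $W$, and $W(0)=1$.
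\end{proof}

\subsection{Reduction to lowest terms}

\begin{proof}[Proof of Proposition~\ref{p:improve}]
Suppose that no $M$ works. After translations we obtain, for each $n\ge2$, functions $F_n,h_n$ and a ball $B_n=B(0,\rho_n)$ that is $n$-admissible for $F_n$, such that \eqref{eq:moderate} holds with $M=n$ and
\begin{equation}\label{eq:contra}
|h_n|_{k,0}>\rho_n^{-b(k+1)}.
\end{equation}
Since $\rho_n\le1/n$, we may form $\KK$ and $\TT$ with these radii.

\emph{Step 1: the denominator has no real zero.} By Lemma~\ref{l:represent}$(ii)$, the functions $f_n=F_n(\rho_n\,\cdot)$ and $(F_nh_n)(\rho_n\,\cdot)$ represent elements $\Phi$ and $\Gamma$ of $\TT$ of valuation at least $-1$. Lemma~\ref{l:order} gives $|f_n|_{N^2,0}\ge\rho_n^{N^2+N}$, whence $\val\Phi\le N^2+N$. In particular $\Phi\ne0$. Write
\[
\Phi=PQ,\qquad\Gamma=RQ,\qquad P,R\text{ coprime},\qquad\val P=0.
\]
(If $\Gamma=0$, take $P=1$.) Then
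\begin{equation}\label{eq:QR}
\val Q=\val\Phi\ge-1,\qquad\val R\ge-1-N^2-N\ge-3N^2.
\end{equation}
Let $a$ be the real point given by a sequence $(a_n)$. By \eqref{eq:moderate}, the Taylor coefficients of $h_n(\rho_n\,\cdot)$ at $a_n$ are moderate. They define a series $H_a\in\KK[[X]]$ with $\tau_a\Gamma=H_a\tau_a\Phi$. Cancelling $\tau_aQ\ne0$, we get $\tau_aR=H_a\tau_aP$. Lemma~\ref{l:coprime} now yields
\begin{equation}\label{eq:nozero}
P(a)\ne0\quad\text{for every real point }a.
\end{equation}

\emph{Step 2: the denominator is not too small.} Let $s=\val P(0)\in[0,\infty)$. We claim that $s\le N(N^2+2)$. Assume the contrary. Let $(P_n)$ represent $P$, and put
\[
u_n=P_n(\cdot/\rho_n),\qquad\phi_n=|u_n|^{1/N},\qquad\theta=(3/4)^{1/N}.
\]
As $\val(\phi_n(0))=s/N>1$, the ball $B(0,\phi_n(0)/(1-\theta))$ lies in $B_n$ for almost all $n$. Let $x_n$ be the point provided by Lemma~\ref{l:descent}, and define $r_n\ge0$ by $|u_n(x_n)|=\frac32r_n^N$. Then $r_n\le\phi_n(x_n)\le\phi_n(0)$, so that
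\begin{equation}\label{eq:rn}
\val(r_n)>N^2+2,\qquad|u_n|\ge\tfrac98r_n^N\text{ on }B(x_n,r_n)\subseteq B_n.
\end{equation}
Let $a$ be the real point given by $a_n=x_n/\rho_n$. By \eqref{eq:nozero}, $r_n>0$ for almost all $n$, and $(1/P_n(a_n))$ is moderate. Put
\[
p_n=J^{N^2}_{x_n}u_n,\qquad q_n=J^{N^2}_{x_n}(F_n/u_n).
\]
Clearly $J^{N^2}_{x_n}F_n=J^{N^2}_0(p_nq_n)$ and $|p_n(0)|\le2r_n^N$.

Each coefficient of $J_{a_n}(f_n/P_n)$ is a fixed polynomial in $1/P_n(a_n)$ and the coefficients of $J_{a_n}f_n$ and $J_{a_n}P_n$. Hence it is moderate, and its class is the corresponding coefficient of $\tau_a\Phi/\tau_aP=\tau_aQ$. Undoing the dilation, we obtain from \eqref{eq:QR} and \eqref{eq:repbound} that
\[
\val(\|q_n\|)\ge-N^2-1,\qquad\val\bigl(\|u_n\|_{N^2+1,B_n}\bigr)\ge-N^2-1.
\]
In view of \eqref{eq:rn}, for almost all $n$ we therefore have $\|p_n\|,\|q_n\|\le1/r_n$ and, by \eqref{eq:taylor},
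\[
|u_n(x_n+y)-p_n(y)|\le\rho_n^{-N^2-2}r_n^{N^2+1}\le\tfrac18r_n^N,\qquad|y|\le r_n.
\]
Thus $|p_n|\ge r_n^N$ on $B(0,r_n)$. So $F_n$ has an algebraic $N$-defect of size $r_n\le\rho_n$ at $x_n\in B_n$. This contradicts admissibility and proves the claim. In particular $s\le3N^3$.

\emph{Step 3: conclusion.} Expanding $1/P$ as a geometric series in $\KK[[X]]$, we see that its coefficients of degree $j$ have valuation at least $-(j+1)s$. By \eqref{eq:QR}, the coefficients of $H_0=R/P$ of degree at most $k$ have valuation at least $-3N^2-3N^3(k+1)$. Hence
\[
\val(|h_n|_{k,0})\ge-3N^2-3N^3(k+1)-k>-b(k+1),
\]
which contradicts \eqref{eq:contra}.
\end{proof}

\section{The local division estimate}\label{s4}

We now remove the a priori bounds on $h$ from Proposition~\ref{p:improve}. All our characterizations rest on the resulting estimate, whose constants do not depend on $F$.

\begin{theorem}\label{t:estimate}
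For every $k\in\N$ there is $M=M(d,N,k)$ such that
\begin{equation}\label{eq:main}
|h|_{k,x}\le\delta^{-M}\|Fh\|_{M,B},\qquad h\in C^\infty(B),
\end{equation}
whenever $B=B(x,\delta)$ is $M$-admissible for $F$.
\end{theorem}

We first need a lemma on jets. It says that near a zero of order $\mu$, formal division is stable up to an error involving the lower order terms of $F$.

\begin{lemma}\label{l:jet}
Let $\mu,k\in\N$ and $A\ge1$. If $|F|_{k+\mu,y}\le A$ and $|F|_{\mu,y}-|F|_{\mu-1,y}\ge1/A$, then every $h$ that is smooth near $y$ satisfies
\[
|h|_{k,y}\le C_{\mu,k}A^{2k+1}\bigl(|Fh|_{k+\mu,y}+|F|_{\mu-1,y}\,|h|_{k+\mu,y}\bigr).
\]
\end{lemma}

\begin{proof}
Let $\Lambda$ be the expression in parentheses, and let subscripts denote homogeneous parts of Taylor series at $y$. For $j\le k$,
\[
F_\mu h_j=(Fh)_{\mu+j}-\sum_{i<\mu}F_ih_{\mu+j-i}-\sum_{\mu<i\le\mu+j}F_ih_{\mu+j-i}.
\]
Since $\C[X]$ has no zero divisors, compactness gives $\|F_\mu\|\|h_j\|\le C\|F_\mu h_j\|$ with $C=C(\mu,k)$. As $\|F_\mu\|\ge1/A$, we find $\|h_j\|\le CA(\Lambda+A|h|_{j-1,y})$. The result follows by induction on $j$.
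\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:estimate}]
Let $(H_\mu)$ be the assertion of the theorem, for all $k$, under the additional assumption $|F|_{\mu,x}\ge\delta$. By Lemma~\ref{l:order}, the theorem follows by applying $(H_{N^2})$ to the ball $B(x,\delta^N)$ and replacing $M$ by $NM$. Lemma~\ref{l:jet}, with $\mu=0$ and $A=1/\delta$, gives $(H_0)$.

Let $\mu\ge1$ and assume $(H_{\mu-1})$. Denote by $m_j$ the value of $M$ that it provides for the order $j$. We may take $(m_j)$ increasing, with $m_j\ge j$. Fix $k$ and set
\[
\nu=b(\mu+1),\qquad\ell=(\nu+1)m_k,\qquad L=\ell+\mu(\ell+1).
\]
Note that $b(L+1)=\nu(\ell+1)$. Let $M'$ be given by Proposition~\ref{p:improve} for the sequence $\gamma_j=2\nu m_j$ and the order $L$. Below, $c$ and $C$ denote varying constants that depend only on $d,N,\mu,k$. We take $M\ge\max\{m_{M'},L+\mu\}$ large in terms of the same data, so that $\delta\le1/M$ is small.

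Let $B=B(x,\delta)$ be $M$-admissible for $F$, with $|F|_{\mu,x}\ge\delta$. By homogeneity, it is enough to show that $\|Fh\|_{M,B}\le1$ implies $|h|_{k,x}\le\delta^{-c}$. Put $\sigma(z)=|F|_{\mu-1,z}$. By $(H_{\mu-1})$,
\begin{equation}\label{eq:IH}
|g|_{j,z}\le\varepsilon^{-m_j}\|Fg\|_{m_j,B(z,\varepsilon)},\qquad g\in C^\infty(B),
\end{equation}
whenever $m_j\le M$, $B(z,\varepsilon)\subseteq B$, and $0<\varepsilon\le\sigma(z)$.

Let $t=\sigma(x)^{1/\nu}$. If $t\ge\delta^3$, then \eqref{eq:IH} with $\varepsilon=\delta^{3\nu}$ finishes the proof. Assume therefore that $t<\delta^3$, so that $B(x,5t)\subseteq B$. Lemma~\ref{l:descent}, with $\phi=\sigma^{1/\nu}$ and $\theta=1/2$, gives a point $y$ such that $\rho=\sigma(y)^{1/\nu}\le t$ and
\begin{equation}\label{eq:y}
\sigma\ge(\rho/2)^\nu\text{ on }B(y,\rho)\subseteq B(x,2t).
\end{equation}

\emph{Step 1: we show that $|h|_{\ell,y}\le\delta^{-c}$.} The function $z\mapsto|F|_{\mu,z}$ has Lipschitz constant at most $C/\delta$ on $B$. Hence
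\[
|F|_{\mu,y}-\sigma(y)\ge\delta-C\delta^2-\delta^3\ge\delta^2.
\]
Lemma~\ref{l:jet} with $A=\delta^{-2}$ gives $|h|_{j,y}\le\delta^{-c}(1+\rho^\nu|h|_{j+\mu,y})$ for $j\le L$. Applying this $\ell+1$ times, we obtain
\begin{equation}\label{eq:iterate}
|h|_{\ell,y}\le\delta^{-c}\bigl(1+\rho^{\nu(\ell+1)}|h|_{L,y}\bigr).
\end{equation}
This settles the case $\rho=0$. If $\rho>0$, then by \eqref{eq:y} we may use \eqref{eq:IH} with $\varepsilon=\rho^{2\nu}$ at every point of $B(y,\rho)$. Thus
\[
\|h\|_{j,B(y,\rho)}\le\rho^{-\gamma_j},\qquad j\le M'.
\]
Proposition~\ref{p:improve} yields $|h|_{L,y}\le\rho^{-b(L+1)}=\rho^{-\nu(\ell+1)}$, and \eqref{eq:iterate} gives the asserted bound.

\emph{Step 2: we return from $y$ to $x$.} If $t=0$, then $y=x$ and we are done, because $\ell\ge k$. Let $t>0$, and put $\pi=(J^\ell_yh)(\cdot-y)$ and $g=h-\pi$. By Step 1, $\|\pi\|_{\ell+1,B}\le\delta^{-c}$, and hence $\|Fg\|_{\ell+1,B}\le\delta^{-c}$. Moreover $J^\ell_y(Fg)=0$. Since $B(x,t^\nu)\subseteq B(y,3t)\subseteq B$, formula \eqref{eq:taylor} gives
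\[
\|Fg\|_{m_k,B(x,t^\nu)}\le\delta^{-c}\,t^{\ell-m_k}=\delta^{-c}\,t^{\nu m_k}.
\]
Now \eqref{eq:IH}, with $z=x$ and $\varepsilon=t^\nu=\sigma(x)$, shows that $|g|_{k,x}\le\delta^{-c}$. Therefore $|h|_{k,x}\le|g|_{k,x}+|\pi|_{k,x}\le\delta^{-c}$, which proves $(H_\mu)$.
\end{proof}

\section{Division of distributions}\label{s5}

In this section $\Omega\subseteq\R^d$ is open and $F\in C^\infty(\Omega)$. We first solve the local division problem and then verify the criterion in concrete situations.

\begin{theorem}\label{t:local}
The following statements are equivalent.
\begin{itemize}
\item[$(i)$] $Z(F)$ has empty interior and the ideal $F\cdot C^\infty(\Omega)$ is closed.
\item[$(ii)$] $F\cdot\D'(\Omega)=\D'(\Omega)$.
\item[$(iii)$] $F\cdot\D'(\Omega)$ contains every compactly supported complex measure.
\item[$(iv)$] For each compact $K\subset\Omega$ there are $N\ge1$ and $\varepsilon>0$ such that $F$ has no smooth $N$-defect of size at most $\varepsilon$ at any point of $K$.
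\item[$(v)$] Statement $(iv)$ holds for algebraic defects in place of smooth ones.
\end{itemize}
\end{theorem}

\begin{proof}
$(i)\Rightarrow(ii)$: By the open mapping theorem, multiplication by $F$ is a topological embedding of $C^\infty(\Omega)$ into itself. By the Hahn--Banach theorem, every compactly supported distribution is then divisible by $F$. Take a partition of unity $(\chi_i)$ in $\D(\Omega)$ and functions $\psi_i\in\D(\Omega)$ with locally finite supports such that $\psi_i=1$ near $\supp\chi_i$. Given $U\in\D'(\Omega)$, write $\chi_iU=FT_i$. Then $U=F\sum_i\psi_iT_i$.

$(ii)\Rightarrow(iii)$ is trivial.

$(iii)\Rightarrow(iv)$: Let $K'\subset\Omega$ be a compact neighborhood of $K$. We claim that for some $j\ge1$,
\begin{equation}\label{eq:sup}
\|h\|_{L^\infty}\le j\|Fh\|_{j,K'},\qquad h\in\D(K').
\end{equation}
Otherwise there are $h_j\in\D(K')$ with $\|Fh_j\|_{j,K'}\le1$ and $\|h_j\|_{L^\infty}\ge j$. The sequence $(Fh_j)$ is bounded in $\D(K')$. Every measure on $K'$ has the form $FT$, and $\langle FT,h_j\rangle=\langle T,Fh_j\rangle$ is bounded in $j$. By the Banach--Steinhaus theorem $(h_j)$ is bounded in $C(K')$, a contradiction. By \eqref{eq:sup} and Lemma~\ref{l:test}, a smooth $(j+2)$-defect on a ball $B(x,r)\subseteq K'$ has size $r\ge1/(jC_j)$.

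$(iv)\Rightarrow(v)$ follows from Lemma~\ref{l:algsmooth}.

$(v)\Rightarrow(i)$: Let $K\subset\Omega$ be compact, and apply $(v)$ to a compact neighborhood $K'$ of $K$. For each $M$ there is $\delta>0$ such that all balls $B(x,\delta)$, $x\in K$, lie in $K'$ and are $M$-admissible. Theorem~\ref{t:estimate} gives, for each $k$, an estimate $\|h\|_{k,K}\le C\|Fh\|_{M,K'}$ on $C^\infty(\Omega)$. Thus multiplication by $F$ is injective and has closed range.
\end{proof}

By a \emph{sequence of defects} we mean a choice, for every $n\ge1$, of a smooth $n$-defect $F=u_nv_n$ of size $r_n\le1/n$ at a point $x_n$. A relabelled subsequence is again a sequence of defects. If $F\cdot\D'(\Omega)\ne\D'(\Omega)$, Theorem~\ref{t:local} provides a sequence of defects with $x_n\to x_\infty\in\Omega$.

\subsection{The role of the {\L}ojasiewicz inequality}

A continuous function $g$ on $\Omega$ \emph{satisfies the {\L}ojasiewicz inequality} if for each compact $K\subset\Omega$ there are $c,s>0$ with
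\[
|g(x)|\ge c\min\{1,\dist(x,Z(g))\}^s,\qquad x\in K.
\]
For $g=F$, this is what Theorem~\ref{t:local}$(iv)$ says about the trivial factorization $u=F$, $v=1$. We show that no other factorization matters if the formal hypersurfaces of $F$ are nonsingular in codimension one, that is, normal.

\begin{theorem}\label{t:normal}
Suppose that for every $x\in Z(F)$ the ring
\[
\C[[X]]/(J_xF,\partial_1J_xF,\dots,\partial_dJ_xF)
\]
is zero or has Krull dimension at most $d-3$. Then $F\cdot\D'(\Omega)=\D'(\Omega)$ if and only if $F$ satisfies the {\L}ojasiewicz inequality.
\end{theorem}

\begin{proof}
Only sufficiency remains to be shown. Suppose that $F$ satisfies the inequality and has a sequence of defects with $x_n\to x_\infty\in\Omega$. Since $|F(x_n)|\le r_n^{n-1}$, there are $y_n\in Z(F)$ with $|y_n-x_n|=O(r_n^m)$ for every $m$. For large $n$ we have $y_n\in B(x_n,r_n)$, so that $v_n(y_n)=0$. Also $u_n(y_n)=O(r_n^m)$ for every $m$. Hence the series
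\[
\Phi_n=\bigl(J_{y_n}u_n-u_n(y_n)\bigr)\cdot J_{y_n}v_n=J_{y_n}F-u_n(y_n)J_{y_n}v_n
\]
converge coefficientwise to $\Phi=J_{x_\infty}F$. Both factors of $\Phi_n$ lie in the maximal ideal $\mm$ of $\C[[X]]$, so $\Phi\in\mm^2$. The hypothesis at $x_\infty$ thus forces $d\ge3$. It also provides $\lambda_1,\dots,\lambda_{d-3}\in\mm$ such that
\[
I=(\Phi,\partial_1\Phi,\dots,\partial_d\Phi,\lambda_1,\dots,\lambda_{d-3})
\]
has finite codimension $e$ as a linear subspace of $\C[[X]]$.

Define $I_n$ in the same way with $\Phi_n$ in place of $\Phi$. By lower semicontinuity of the rank, $I_n+\mm^{e+1}$ has codimension at most $e$ for large $n$. The chain $I_n+\mm^i$, $0\le i\le e+1$, is then not strictly decreasing, and Nakayama's lemma gives $\mm^e\subseteq I_n$. On the other hand, $I_n$ lies in the ideal generated by the $\lambda_i$ and the two factors of $\Phi_n$. These are $d-1$ elements of $\mm$, which contradicts Krull's height theorem.
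\end{proof}

For instance, the theorem applies to $x_1^3+x_2^3+x_3^3+a(x_4)x_3$ for any real smooth function $a$. Here the {\L}ojasiewicz inequality follows from $|x_1^3-\xi^3|\ge|x_1-\xi|^3/4$ for real $\xi$. The next example shows that $d-3$ cannot be replaced by $d-2$. It also shows that factorizations of germs cannot replace factorizations on small balls in Theorem~\ref{t:local}.

\begin{example}
On $\R^3$, with $\zeta$ the real cube root of $z$, consider the smooth function
\begin{align*}
F(x,y,z)&=x^3-zy^3+e^{-1/z^2}(x-\zeta y)\\
&=\bigl(x^2+\zeta xy+\zeta^2y^2+e^{-1/z^2}\bigr)(x-\zeta y).
\end{align*}
We have $|F|\ge|x-\zeta y|^3/4$, so $F$ satisfies the {\L}ojasiewicz inequality. Its only singular zero is the origin. There the Taylor series is $x^3-zy^3$, which is irreducible by Eisenstein's criterion, and the ring in Theorem~\ref{t:normal} has dimension one. Hence no germ of $F$ is a product of two nonunits. Nevertheless, for every $N$ and all small $t>0$, the displayed factorization is a smooth $N$-defect of size $t^{N+1}$ at $(0,0,t)$. Therefore $F\cdot\D'(\R^3)\ne\D'(\R^3)$.
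\end{example}

\subsection{Blow-ups and elliptic equations}

A sequence of defects can be rescaled to a factorization of a homogeneous polynomial.

\begin{lemma}\label{l:blowup}
Let $F$ have a sequence of defects such that $|F|_{m,x_n}\ge r_n$ for some fixed $m$ and all large $n$. After passing to a subsequence, there are $c_n>0$, $0<t_n\le r_n$, and factorizations
\[
c_nF(x_n+t_n\,\cdot)=U_nV_n
\]
on balls exhausting $\R^d$, with the following properties.
\begin{itemize}
\item[$(i)$] $U_n$ has no zeros.
\item[$(ii)$] $U_n\to U$ and $V_n\to V$ locally uniformly with all derivatives, where $U,V$ are nonzero homogeneous polynomials and $\deg U\ge1$.
\item[$(iii)$] With $\mu=\deg(UV)$, we have $|F|_{\mu-1,x_n}=O(t_n^s)$ for every $s$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $u_{n,l}$ and $v_{n,l}$ be the homogeneous parts of degree $l$ of $J_{x_n}u_n$ and $J_{x_n}v_n$. By a diagonal argument, we may assume that the limits
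\[
\lambda_l=\lim_n\frac{\log\|u_{n,l}\|}{\log r_n},\qquad\kappa_l=\lim_n\frac{\log\|v_{n,l}\|}{\log r_n}
\]
exist in $[-1,\infty]$ for all $l$. We have $\lambda_0=\infty$. By submultiplicativity, $|u_n|_{m,x_n}$ and $|v_n|_{m,x_n}$ are at least $r_n^2$ for large $n$. So there are least indices $i\ge1$ and $j\ge0$ with $\lambda_i<\infty$ and $\kappa_j<\infty$. Choose $A>\max\{\lambda_i,\kappa_j\}+2$, and put $t_n=r_n^A$ and
\[
U_n=\frac{u_n(x_n+t_n\,\cdot)}{t_n^i\|u_{n,i}\|},\qquad V_n=\frac{v_n(x_n+t_n\,\cdot)}{t_n^j\|v_{n,j}\|}\qquad\text{on }B(0,r_n/t_n).
\]
The terms of $J_0U_n$ of degree less than $i$ tend to zero, and its part of degree $i$ has norm one. Each derivative of $U_n$ of order greater than $i$ is uniformly $O(t_nr_n^{-1}\|u_{n,i}\|^{-1})$, and so tends to zero. The same reasoning applies to $V_n$, and $(ii)$ holds along a subsequence. Finally, if $l+l'<i+j$, then one factor of $u_{n,l}v_{n,l'}$ is $O(r_n^s)$ for every $s$ and the other is $O(1/r_n)$. This gives $(iii)$.
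\end{proof}

\begin{remark}
This quickly recovers H\"ormander's sufficient condition. Suppose that $F$ is nowhere flat and that each function $x\mapsto|F|_{l,x}$ satisfies the {\L}ojasiewicz inequality. If division failed, then by $(iii)$ the $(\mu-1)$-jet of $U_nV_n$ would vanish at some points $z_n\to0$. By $(i)$ the same would hold for $V_n$. Hence $J_0^{\mu-1}V=0$, although $V\ne0$ and $\deg V<\mu$.
\end{remark}

Consider now an operator
\[
\mathcal L=\sum_{i,j}a_{ij}\partial_i\partial_j+\sum_ia_i\partial_i+a_0
\]
with real smooth coefficients and with $(a_{ij})$ positive definite. The next theorem needs no information about the singular part of the nodal set.

\begin{theorem}\label{t:elliptic}
Let $\Omega$ be connected, and let $F\not\equiv0$ be a real solution of $\mathcal LF=0$. Then $F\cdot\D'(\Omega)=\D'(\Omega)$, and
\[
F\cdot C^\infty(\Omega)=\{g\in C^\infty(\Omega)\mid g=0\text{ on }Z(F)\}.
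\]
\end{theorem}

\begin{proof}
Let $H\ne0$ be a real homogeneous polynomial that is harmonic after a linear change of variables. We use two facts about $H$.
\begin{itemize}
\item[(a)] If real continuous functions $f_n$ converge to $H$ locally uniformly, then each point of $Z(H)$ is a limit of zeros of the $f_n$. Indeed, by the maximum principle $H$ takes both signs near each of its zeros.
\item[(b)] Every polynomial vanishing on $Z(H)$ is divisible by $H$. This is Murdoch's division lemma \cite[Lemma 2.1]{LM}, applied to real and imaginary parts.
\end{itemize}

By Aronszajn's strong unique continuation theorem \cite{Aronszajn}, $F$ is nowhere flat. If division fails, Lemma~\ref{l:blowup} therefore applies to a sequence of defects with $x_n\to x_\infty\in\Omega$. The limit $H=UV$ of the functions $c_nF(x_n+t_n\,\cdot)$ is real and solves $\sum a_{ij}(x_\infty)\partial_i\partial_jH=0$. By (a), each point of $Z(H)$ is a limit of zeros of $U_nV_n$, that is, of $V_n$. Thus $V$ vanishes on $Z(H)$, and $H$ divides $V$ by (b). This is impossible, since $V\ne0$ and $\deg V<\deg H$. Hence the statements of Theorem~\ref{t:local} hold. In particular, $F\cdot C^\infty(\Omega)$ is closed.

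By Whitney's spectral theorem \cite{Whitney}, the closure of this ideal consists of all $g$ with $J_xg\in J_xF\cdot\C[[X]]$ for every $x\in\Omega$. We check this for $g$ vanishing on $Z(F)$, following \cite[Section 2]{LM}. Let $H$ be the lowest nonzero homogeneous part of $J_xF$. It solves $\sum a_{ij}(x)\partial_i\partial_jH=0$. If $J_xg\ne0$, then rescaling at $x$ and (a) show that the lowest nonzero homogeneous part of $J_xg$ vanishes on $Z(H)$. By (b) it equals $HW$ for a homogeneous polynomial $W$. The function $g-F\,W(\cdot-x)$ vanishes on $Z(F)$ and has higher order at $x$ than $g$. Iterating, we obtain $J_xg\in J_xF\cdot\C[[X]]$.
\end{proof}

\begin{remark}
When $g$ is itself a solution, the regularity of $g/F$ is a higher order boundary Harnack principle, and we do not claim that case as new. It is due to Logunov and Malinnikova \cite{LM} in the analytic setting. Schauder estimates for non-analytic coefficients were obtained by Terracini, Tortone, and Vita \cite{TTV} in the plane, and recently by Vita \cite{Vita}. In Theorem~\ref{t:elliptic} the numerator satisfies no equation.
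\end{remark}

\section{Division in spaces of Gelfand--Shilov type}\label{s6}

We finally turn to the weighted spaces of \cite{NS}. Let $E$ be a solid translation-invariant Banach function space of bounded type \cite[Definition 2.1]{NS}. Thus $E\ne\{0\}$ is a solid Banach space continuously embedded in $L^1_{\mathrm{loc}}(\R^d)$, translations are uniformly bounded on $E$, and $E$ is a Banach convolution module over $L^1$. Such a space contains the indicator functions of compact sets \cite[Remark 2.2]{NS}. Let $1\le w_0\le w_1\le\cdots$ be continuous functions on $\R^d$. We assume that for each $n$ there are $m$ and $C$ with
\begin{equation}\label{eq:weights}
\sup_{|y|\le1}w_n(x+y)\le Cw_m(x),\qquad w_n(x)^2\le Cw_m(x),\qquad x\in\R^d.
\end{equation}
The space $E^\infty_\W$ is a Fr\'echet space for the norms $\|f\|_{(n)}=\max_{|\alpha|\le n}\|f^{(\alpha)}w_n\|_E$. Every element of
\[
\OO_\W=\{F\in C^\infty(\R^d)\mid\text{for each }\alpha\text{ there is }n\text{ with }F^{(\alpha)}/w_n\in L^\infty\}
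\]
acts continuously on $E^\infty_\W$ by multiplication, and on its dual by transposition. Under \eqref{eq:weights}, $\OO_\W$ is exactly the multiplier space of $(L^\infty)^\infty_\W$; see \cite[Corollary 5.7 and Theorem 5.9]{NS}.

The following lemma lets us pass between local and global estimates.

\begin{lemma}\label{l:localglobal}
For each $n$ there are $m$ and $C$ such that the following hold.
\begin{itemize}
\item[$(i)$] For $f\in E^\infty_\W$, the function $x\mapsto w_n(x)\|f\|_{n,B(x,1)}$ has norm at most $C\|f\|_{(m)}$ both in $E$ and in $L^\infty$.
\item[$(ii)$] If $g\in\D(\R^d)$ is supported in $B(x,1)$, then $\|g\|_{(n)}\le Cw_m(x)\|g\|_{n,B(x,1)}$.
\end{itemize}
\end{lemma}

\begin{proof}
$(i)$ By the Sobolev inequality and \eqref{eq:weights}, for some $m\ge n+d$,
\[
w_n(x)\|f\|_{n,B(x,1)}\le C\sum_{|\alpha|\le n+d}\bigl(|f^{(\alpha)}|w_m\bigr)*1_{B(0,2)}(x).
\]
Convolution with $1_{B(0,2)}$ is bounded on $E$. It is also bounded from $E$ to $L^\infty$, because $E\subseteq L^1_{\mathrm{loc}}$ and translations are uniformly bounded. It remains to use solidity.

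$(ii)$ This follows from solidity, \eqref{eq:weights}, and $\sup_x\|1_{B(x,1)}\|_E<\infty$.
\end{proof}

For $n\ge1$ put $\varepsilon_n(x)=1/(nw_n(x))$. Let $F\in\OO_\W$. By \eqref{eq:weights}, for all $n,M\ge1$ there is $n'\ge M$ such that
\begin{equation}\label{eq:eps}
\varepsilon_{n'}(x)\le\inf_{y\in B(x,1)}\varepsilon_n(y)^M,\qquad\|F\|_{M,B(x,1)}\le1/\varepsilon_{n'}(x),\qquad x\in\R^d.
\end{equation}

\begin{theorem}\label{t:weighted}
Assume \eqref{eq:weights} and let $F\in\OO_\W$. The following statements are equivalent.
\begin{itemize}
\item[$(i)$] Multiplication by $F$ is injective on $E^\infty_\W$ and has closed range.
\item[$(ii)$] $F\cdot(E^\infty_\W)'=(E^\infty_\W)'$.
\item[$(iii)$] $F\cdot(E^\infty_\W)'$ contains every finite complex measure.
\item[$(iv)$] There are $N,n\ge1$ such that, for every $x\in\R^d$, $F$ has no smooth $N$-defect of size at most $\varepsilon_n(x)$ at $x$.
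\item[$(v)$] Statement $(iv)$ holds for algebraic defects in place of smooth ones.
\end{itemize}
In particular, these statements do not depend on $E$.
\end{theorem}

\begin{proof}
$(i)\Rightarrow(ii)$: Use the open mapping and Hahn--Banach theorems.

$(ii)\Rightarrow(iii)$: Finite measures belong to $(E^\infty_\W)'$ by Lemma~\ref{l:localglobal}$(i)$.

$(iii)\Rightarrow(iv)$: The Banach--Steinhaus argument for \eqref{eq:sup}, with $E^\infty_\W$ in place of $\D(K')$, gives $j$ such that $\|h\|_{L^\infty}\le j\|Fh\|_{(j)}$ for all $h\in E^\infty_\W$. By Lemmas~\ref{l:test} and~\ref{l:localglobal}$(ii)$, a smooth $(j+2)$-defect of size $r$ at $x$ then satisfies $1/r\le Cw_m(x)$, with $C$ and $m$ independent of $x$ and $r$. Take $N=j+2$ and $n>\max\{C,m\}$.

$(iv)\Rightarrow(v)$: This follows from Lemma~\ref{l:algsmooth} and \eqref{eq:eps}.

$(v)\Rightarrow(i)$: Given $k$, let $M$ be as in Theorem~\ref{t:estimate} and $n'$ as in \eqref{eq:eps}. Every ball $B(x,\varepsilon_{n'}(x))$ is $M$-admissible for $F$. By Theorem~\ref{t:estimate} and \eqref{eq:weights}, there are $l\ge M$ and $C$ such that
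\[
w_k(x)|h|_{k,x}\le Cw_l(x)\|Fh\|_{l,B(x,1)},\qquad x\in\R^d,\ h\in E^\infty_\W.
\]
Solidity and Lemma~\ref{l:localglobal}$(i)$ give $\|h\|_{(k)}\le C\|Fh\|_{(m)}$ for some $m$. As $k$ was arbitrary, $(i)$ follows.
\end{proof}

For solutions of elliptic equations the criterion reduces to a lower bound for one jet. This covers, for example, the Fourier transforms of real even measures on a sphere centered at the origin.

\begin{corollary}
Assume \eqref{eq:weights}. Let $\mathcal L$ be uniformly elliptic on $\R^d$, with real smooth coefficients that are bounded together with their gradients. Let $F\in\OO_\W$ be a real solution of $\mathcal LF=0$. Then $F\cdot(E^\infty_\W)'=(E^\infty_\W)'$ if and only if there is $m\ge1$ with $|F|_{m,x}\ge\varepsilon_m(x)$ for all $x\in\R^d$.
\end{corollary}

\begin{proof}
Necessity follows from Theorem~\ref{t:weighted}$(v)$, Lemma~\ref{l:order}, and \eqref{eq:eps}. Conversely, if Theorem~\ref{t:weighted}$(iv)$ fails, there is a sequence of defects with $r_n\le\varepsilon_n(x_n)$. The lower bound gives $|F|_{m,x_n}\ge r_n$ for $n\ge m$, so Lemma~\ref{l:blowup} applies. Along a subsequence, the matrices $(a_{ij}(x_n+t_n\,\cdot))$ converge locally uniformly to a constant positive definite matrix. Thus $UV$ is harmonic after a linear change of variables, and we reach the same contradiction as in the proof of Theorem~\ref{t:elliptic}.
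\end{proof}

It remains to derive the theorem stated in the Introduction.

\begin{proof}[Proof of Theorem~\ref{t:intro}]
Take $E=L^\infty$ and $w_n(x)=(2+|x|)^n$. Then \eqref{eq:weights} holds, $E^\infty_\W=\S$, and $\OO_\W=\OO_M$. Moreover,
\[
(2+|x|)^{-2n}\le\varepsilon_n(x)\le(2+|x|)^{-n}.
\]
Hence statements $(i)$--$(iv)$ of Theorem~\ref{t:intro} are equivalent, in this order, to statements $(ii)$--$(v)$ of Theorem~\ref{t:weighted}. The two forms of $(i)$ agree because the Fourier transform is an automorphism of $\S'$ that carries $S*T$ to a constant multiple of $F\cdot\widehat T$.
\end{proof}

\end{document}
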